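\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newcommand{\IR}{\mathbb R}
\newcommand{\IF}{\mathbb F}
\newcommand{\KK}{\mathcal K}
\newcommand{\NN}{\mathcal N}
\newcommand{\DD}{\mathcal D}
\newcommand{\ov}[1]{\overline{#1}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\inj}{inj}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Question}[equation]{Question}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\numberwithin{equation}{section}

\title[Failure of a priori diameter bounds]{Failure of a priori diameter bounds for non-collapsed Ricci flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
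In every dimension $n\geq5$ we construct a sequence of smooth Ricci flows on a fixed closed manifold, defined on $[0,2]$, whose initial metrics converge smoothly and whose diameters at time $1$ tend to infinity. The flows have positive scalar curvature, and their curvature is uniformly bounded away from time $1$. So the a priori diameter estimate known in dimension $3$ is false in higher dimensions, and $\IF$-compactness of non-collapsed Ricci flows cannot be improved to Gromov--Hausdorff compactness of their time-slices. For $n\geq4$ we also show that arbitrarily close points can move arbitrarily far apart in unit time, under uniform bounds on the initial geometry.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Opening}
Where the curvature of a Ricci flow is unbounded, the flow equation does not tell us how much distances can grow. Bamler's compactness and structure theory \cite{Ba1,Ba2,Ba3} is designed to work without this information. It replaces points by conjugate heat kernels, and its notion of convergence ignores regions of small heat kernel measure. This leaves open whether the time-slices themselves, viewed as metric spaces, are under control. The simplest version of the problem is the following.

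\begin{Question}\label{Q}
Consider the Ricci flows on a closed manifold whose initial metrics lie in a $C^\infty$-compact set. Are the diameters of their time-slices uniformly bounded on bounded time-intervals, for as long as the flows exist?
\end{Question}

The answer is yes in dimension $3$. We will show that it is no in every dimension $n\geq5$, and that the local form of the question has a negative answer for $n\geq4$.

\subsection{Historical context}
The problem of bounding the diameter in dimension $3$ goes back to Perelman \cite{Pe}. Topping \cite{To} estimated the diameter by $\int|R|^{(n-1)/2}$ in all dimensions. Distance distortion estimates under a scalar curvature bound are due to Bamler and Zhang \cite{BZ}, and diameter bounds for large classes of K\"ahler--Ricci flows are due to Guo, Phong, Song and Sturm \cite{GPSS}.

Building on \cite{Ba3}, Fang and Li \cite{FL} settled Perelman's problem. Li \cite{Li} extended their result to singular flows in dimension $3$. For normalized initial data his bound depends only on the time and the initial diameter, which answers Question~\ref{Q} for $n=3$. He also proved Gromov--Hausdorff convergence of the time-slices.

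In general dimensions, Bamler bounds the expansion of distances between conjugate heat kernels near almost selfsimilar points, at times that lie a definite amount before the basepoints \cite[Proposition~9.1]{Ba3}. In \cite[Section~3]{Ba3} he expresses the expectation that there is no general expansion bound. Lee, Naber and Neumayer \cite{LNN} showed that lower bounds on entropy and scalar curvature do not control the distance function of a metric; in their examples the degeneration is present from the start. We know of no earlier example in which the flow produces it from smoothly convergent initial data.

\subsection{Key difficulties and proof strategy}
Our examples do not stretch anything. They lengthen paths by removing shortcuts. Consider a region that is close to $S^2\times\IR^{n-2}$, and let $P(z)$ be the time at which the sphere over $z$ is due to vanish. If $P$ has no critical points, then no singularity should form. Instead a front, modeled on the Bryant soliton times $\IR^{n-3}$, should pass through the base and leave the domain $\{P>t\}$ behind at time $t$. If $\{P>0\}$ contains a long winding finger, then the time-$0$-slice has large diameter.

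There are two difficulties. First, we must realize such a function $P$ by an arbitrarily small perturbation of one fixed initial metric. We will use the product of a degenerate neckpinch with a flat torus. Second, we must show that the front remains smooth. Its curvature is unbounded along our sequence, the flow has no curvature sign, and its symmetry group has orbits of codimension $n-2$. We will deal with this using maximum principles for the Hessians of solutions to the heat equation.

\section{Main results}

\subsection{The diameter}

\begin{Theorem}\label{Thm_diam}
Let $n\geq5$ and $M=S^3\times T^{n-3}$. There are smooth Ricci flows $(M,(g_{i,t})_{t\in[0,2]})$ of positive scalar curvature such that:
\begin{enumerate}[label=(\alph*)]
\item $g_{i,0}$ converges in $C^\infty$ to a Riemannian metric on $M$.
\item The curvature of $g_{i,t}$ is bounded uniformly in $i$ on every compact subset of $[0,2]\setminus\{1\}$.
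\item $\diam(M,g_{i,1})\to\infty$.
\end{enumerate}
\end{Theorem}

By (a) and Perelman's monotonicity formula, these flows satisfy a uniform entropy bound. So the theory of \cite{Ba2,Ba3} applies to them, and we obtain:

\begin{Corollary}
If $n\geq5$, then there is a non-collapsed, $\IF$-convergent sequence of Ricci flows on a closed $n$-manifold, with smoothly convergent initial metrics, whose slices at a fixed interior time are not precompact in the Gromov--Hausdorff topology.
\end{Corollary}

\subsection{Expansion of distances}

\begin{Theorem}\label{Thm_dist}
For $n\geq4$ there is a constant $C(n)$ such that the following holds for every $L<\infty$. There are Ricci flows $(M,(g_{i,t})_{t\in[0,2]})$ on $M=S^3\times T^{n-3}$ and points $p_i,q_i\in M$ such that $g_{i,0}$ converges smoothly to a metric with $R>0$, $|{\Rm}|\leq C$ and $\inj\geq C^{-1}$, and
\[ d_{g_{i,0}}(p_i,q_i)\to0,\qquad d_{g_{i,1}}(p_i,q_i)\geq L. \]
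\end{Theorem}

These theorems disprove a priori estimates. We do \emph{not} decide whether the diameter of a single flow can tend to infinity at its first singular time. Question~\ref{Q} also remains open for $n=4$, because there the initial diameter in Theorem~\ref{Thm_dist} depends on $L$.

\section{Outline of the proof and structure of the paper}
In Section~\ref{sec_ramp} we prove a local regularity theorem. It applies near a \emph{ramp}, which is an almost cylindrical region where the size of the spheres has a small but definite linear slope. It bounds the curvature in terms of this slope, for the entire time during which the front passes through.

In Section~\ref{sec_Y} we construct a degenerate neckpinch on $S^3$ whose vanishing time has the profile $s^k$, for a large odd $k$. In Section~\ref{sec_pert} we multiply it by a torus and perturb the profile to
\[ s^k+\eta^{k-1}a_1(\theta)s+\eta^ka_0(\theta). \]
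Here $a_0,a_1$ are trigonometric polynomials, which can be prescribed at the final time because they have backward heat extensions. The nonlinear errors are of order $\eta^{2k-2}$, up to a loss that is independent of $k$. So they are negligible for large $k$, and shortly before the singular time the critical region is covered by ramps. In Section~\ref{sec_proofs} we choose $a_0,a_1$ and prove the main theorems.

Several tools come from earlier work. Degenerate neckpinches with polynomial profiles, and their construction by a topological argument, are due to Angenent and Vel\'azquez \cite{AV} for mean curvature flow and to Angenent, Isenberg and Knopf \cite{AIK} for Ricci flow. We give a construction because we need specific error estimates. The comparison of linearized Ricci flows with $R$ is due to Anderson and Chow \cite{AC}, and weights of the form $R^E$ were used by Bamler and Kleiner \cite{BK}. Using this comparison to propagate approximate symmetries is an idea of Brendle \cite{Br1,Br2}. For a recent study of ancient flows with a linear profile see Bamler and Lai \cite{BL}.

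\section{Conventions and preliminary results}

\subsection{Basic conventions}
We fix $n$ and the numbers
\[ k=1001,\qquad N=1500,\qquad \beta=5/k,\qquad \gamma=10^{-5}. \]
Our flows start at a time $-\tau_0<0$, and we write $\tau=-t$. The letters $C,c$ denote positive constants. Until the end of Section~\ref{sec_Y} they are independent of $\tau_0$.

\subsection{Heat kernels}
Let $\square=\partial_t-\triangle$, and let $\nu_{p,t;t'}$ be the conjugate heat kernel measure based at $(p,t)$. For every $t'\leq t$ there is an \emph{$H_n$-center} of $(p,t)$ at time $t'$. This is a point $z$ with $\int d_{t'}^2(z,\cdot)\,d\nu_{p,t;t'}\leq H_n(t-t')$, where $H_n$ is a dimensional constant \cite[Section~3]{Ba1}.

If $\square x=0$, then $\square|\nabla x|^2=-2|\nabla^2x|^2$, so Lipschitz bounds are preserved. Given $(x_0,t_0)$, let $\varrho$ be the solution to $\square\varrho=0$ with initial condition $d_{t_0}(x_0,\cdot)$. Since $e^{b\varrho+b^2t}$ is a supersolution for all $b$, we have for $t_0\leq t'\leq t$ and $a\geq0$
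\begin{equation}\label{eq_tail}
\nu_{p,t;t'}\big(\{\varrho\geq\varrho(p,t)+a\}\big)\leq e^{-a^2/4(t-t_0)}.
\end{equation}
If $x_0$ is an $H_n$-center of $(p,t)$, then $\varrho(p,t)\leq\sqrt{H_n(t-t_0)}$.

\subsection{Invariant metrics}
Let $M=S^3\times T^{n-3}$, where $SO(3)$ acts on $S^3$ with two fixed points. We allow $n=3$. All our metrics are invariant. Away from the fixed set they have the form $g_B+u\,g_S$, where $g_B$ is a metric on the orbit space and $g_S$ is the round metric on $S^2$ with $\Ric=\frac12g_S$. The function $u$ extends smoothly by $0$ to the fixed set. The tangent plane of an orbit has sectional curvature at most $1/2u$, and for invariant $x$ the restriction of $\nabla^2x$ to this plane is $\frac1{2u}\langle\nabla u,\nabla x\rangle g$.

Set $w:=u+t$ and $Q:=|\nabla u|^2/u$. Then $Q=2$ on the fixed set, and along a Ricci flow
\begin{equation}\label{eq_w}
\square w=-Q,\qquad \square Q\leq-\frac{\langle\nabla Q,\nabla u\rangle}{u}+\frac{Q(2-Q)}{2u}.
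\end{equation}
On the shrinking cylinder that vanishes at time $0$ we have $u=\tau$, $w=0$ and $R=1/\tau$.

We always assume that the initial metric satisfies, for a fixed constant $C_0$,
\begin{equation}\label{eq_init}
R>0,\quad Q\leq3,\quad \inj\geq C_0^{-1}R^{-1/2},\quad |\nabla^j{\Rm}|\leq C_0R^{1+j/2}\ \ (j\leq5).
\end{equation}
The first two conditions are preserved. A partition of unity at the scale $R^{-1/2}$ gives the Sobolev inequality $\|v\|_{2n/(n-2)}^2\leq C\int(|\nabla v|^2+Rv^2)$ at the initial time. So by \cite{Pe} the flow is $\kappa$-noncollapsed at all scales, with $\kappa=\kappa(n,C_0)$.

\subsection{The linearized equation}
The tensors $\Ric$ and $\nabla^2x$, where $\square x=0$, solve the Lichnerowicz heat equation. Every solution $h$ of this equation satisfies $\square|h|\leq2\Lambda|h|$. Here $\Lambda$ is the maximum of $0$ and the largest eigenvalue of $\Rm$ acting on symmetric $2$-tensors.

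Let $\KK$ be the set of normalized jets $(R^{-1}\Rm,R^{-3/2}\nabla\Rm,R^{-2}\nabla^2\Rm)$ at points of $S^2\times\IR^{n-2}$ and of $\mathrm{Bry}\times\IR^{n-3}$. Here $\mathrm{Bry}$ is the $3$-dimensional Bryant soliton \cite{Bry}. It has positive curvature and is asymptotically cylindrical, so $\KK$ is compact.

\begin{Lemma}\label{Lem_AC}
(a) On the product of a rotationally symmetric $3$-manifold with $R>0$ and a flat manifold we have $\Lambda\leq|{\Ric}|^2/R$.

(b) If $E>1$ is close enough to $1$, then there is a $c_E>0$ such that on $\KK$
\[ 2E\frac{|{\Ric}|^2}{R}-E(E-1)\frac{|\nabla R|^2}{R^2}\geq2\Lambda+c_ER. \]
\end{Lemma}

\begin{proof}
Let $K_0$ and $K_1$ be the curvatures of the radial planes and the orbit plane. The non-zero eigenvalues of $\Rm$ are among $-K_0$, $-K_1$ and the roots of $q^2-K_1q-2K_0^2$. The number
\[ q:=\frac{|{\Ric}|^2}R=\frac{3K_0^2+2K_0K_1+K_1^2}{2K_0+K_1} \]
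exceeds $0$, $-K_0$ and $-K_1$, and it satisfies
\[ q^2-K_1q-2K_0^2=\frac{K_0^2(K_0-K_1)^2}{(2K_0+K_1)^2}. \]
This proves (a), with equality only if $K_0=0$ or $K_0=K_1$.

On $\mathrm{Bry}$, write $\nabla^2f=\Ric$ and denote radial derivatives by primes. The identities $R'=-4K_0f'$ and $K_1'=(u'/u)(K_0-K_1)$ give
\[ \big(u^{3/2}(K_0-K_1)\big)'=-u^{3/2}K_0f'<0. \]
So on $\KK$ equality in (a) holds only on the cylinder and at the tip. In both cases $\nabla R=0$. The difference between the left-hand side in (b) and $2\Lambda$ equals
\[ 2(q-\Lambda)+(E-1)\big(2q-E|\nabla R|^2/R^2\big). \]
The last bracket is positive near the set $\{q=\Lambda\}$, so (b) follows by compactness.
\end{proof}

Fix $E\in(1,1+\gamma/100]$ such that (b) holds for $E$ and for $2E-1$. Then fix $\delta>0$ so small that both inequalities hold, with smaller constants, within distance $\delta$ of $\KK$.

\begin{Definition}
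A point is \textbf{$\delta$-controlled} if its normalized jet has distance at most $\delta$ from $\KK$, or if $|\nabla^j{\Rm}|\leq\delta\tau_0^{-1-j/2}$ at this point for $j\leq2$. A flow is $\delta$-controlled if all its points are.
\end{Definition}

By Shi's estimates and (\ref{eq_init}), a $\delta$-controlled flow satisfies
\begin{equation}\label{eq_Shi}
|\partial_tR|\leq C(R+\tau_0^{-1})^2,\qquad|\nabla^j{\Rm}|\leq C(R+\tau_0^{-1})^{1+j/2}\quad(j\leq3).
\end{equation}

\section{A local regularity theorem}\label{sec_ramp}

\subsection{Statement of the result}

\begin{Definition}\label{Def_ramp}
A point $(x_0,t_0)$ is the center of a \textbf{$\sigma$-ramp at scale $r$} if, after rescaling to $r=1$, there are invariant functions $x^1,\ldots,x^{n-2}\in C^\infty(M)$ such that the following holds at time $t_0$. Set $b^1:=\sigma$, $b^i:=0$ for $i>1$, and
\[ K^i:=\nabla^2x^i-b^i\Ric,\qquad G^{ij}:=\langle\nabla x^i,\nabla x^j\rangle+b^ib^jR-\delta^{ij}. \]
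\begin{enumerate}
\item On $B(x_0,\sigma^{-\gamma})$ we have $|K^i|\leq\sigma^{1+\gamma}R$, $|G^{ij}|\leq\sigma^\gamma$, $R\geq\frac12$ and $|\nabla u|\leq C_0\sigma$.
\item On $M$ the quantities $u,|{\Rm}|,|\nabla x^i|,|\nabla^2x^i|$ are at most $\sigma^{-100}$.
\end{enumerate}
We call $\sigma r$ the \textbf{slope} of the ramp.
\end{Definition}

If $\sigma$ is small and $C_0$ is large, then Condition (1) holds in each of the following two cases.
\begin{enumerate}[label=(R\arabic*)]
\item In invariant coordinates $z\in\IR^{n-2}$, $|z|\leq4\sigma^{-\gamma}$, the metric differs from $(1+\sigma z_1)g_S+dz^2$ by $O(\sigma^{1+4\gamma}(1+|z|^2))$ in $C^2$. Here we take $x^i=z_i$ and use $\nabla^2z_1\approx\frac\sigma2g_S$.
\item The ball of radius $4\sigma^{-\gamma}$ is a ball in $\mathrm{Bry}\times\IR^{n-3}$ on which $R\geq1$, and the soliton is scaled so that $R+|\nabla f|^2=\sigma^{-2}$. Here we take $x^1=\sigma(f-f(x_0))$ and the Euclidean coordinates, so that $K^i$ and $G^{ij}$ vanish.
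\end{enumerate}
In both cases we extend $x^i$ to $M$ by a cutoff. Condition (2) then reduces to the bounds on $u$ and $\Rm$.

\begin{Proposition}\label{Prop_ramp}
If $U<\infty$ and $\sigma\leq\ov\sigma(U)$, then the following holds. Suppose that the flow is $\delta$-controlled up to time $t$. Let $(x_0,t_0)$ be the center of a $\sigma$-ramp at a scale $r$ with $r^2\leq U\tau_0$ and $0\leq t-t_0\leq8r^2$. If $(x_0,t_0)$ is an $H_n$-center of $(p,t)$, then:
\begin{enumerate}[label=(\alph*)]
\item $R(p,t)\leq2(\sigma r)^{-2}$.
\item $(p,t)$ is $\frac\delta2$-controlled, and $Ru\leq C$ at $(p,t)$.
\item $|w(p,t)-w(x_0,t_0)|\leq C\sigma r^2$.
\end{enumerate}
\end{Proposition}

\subsection{Proof}
We may assume that $r=1$ and $t_0=0$; this changes $w$ only by scaling and an additive constant. Extend the functions $x^i$ by the heat equation, and define $K^i,G^{ij}$ at all times by the same formulas. Let $\varrho$ be as in (\ref{eq_tail}).

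\emph{Step 1: Weighted estimates.}
For $(E',b)=(E,1)$ or $(2E-1,2)$, consider $\Psi_b:=(R+1)^{E'}e^{b\varrho+At}$. Then
\[ \frac{\square\Psi_b}{\Psi_b}=\frac{2E'|{\Ric}|^2}{R+1}-E'(E'-1)\frac{|\nabla R|^2}{(R+1)^2}-2E'b\frac{\langle\nabla R,\nabla\varrho\rangle}{R+1}-b^2|\nabla\varrho|^2+A. \]
At points whose jet is close to $\KK$, the first two terms are at least $2\Lambda+cR-C$ by Lemma~\ref{Lem_AC}(b), and the third is $O(\sqrt{R+1})$. At all other points the curvature terms are bounded by $C(U)$. So for $A=A(U)$ large
\begin{equation}\label{eq_Psi}
\square\Psi_b\geq\big(2\Lambda+c(R+1)\big)\Psi_b.
\end{equation}
At time $0$ we have $|K^i|\leq\sigma^{1+\gamma}\Psi_1$ and $|G^{ij}|\leq\sigma^\gamma e^\varrho$ on all of $M$. Indeed, outside $B(x_0,\sigma^{-\gamma})$ the factor $e^\varrho$ exceeds any fixed power of $\sigma^{-1}$. Since $K^i$ solves the Lichnerowicz heat equation, we obtain
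\[ |K^i|\leq\sigma^{1+\gamma}\Psi_1 \]
at all times. Next,
\[ \square G^{ij}=-2\langle K^i,K^j\rangle-2b^i\langle\Ric,K^j\rangle-2b^j\langle\Ric,K^i\rangle, \]
so $|\square G^{ij}|\leq C\sigma^{2+\gamma}(R+1)\Psi_2$. By (\ref{eq_Psi}) and the maximum principle,
\[ |G^{ij}|\leq\sigma^\gamma e^{\varrho+t}+C\sigma^{2+\gamma}\Psi_2. \]

\emph{Step 2: The curvature bound.}
Consider the subsets of spacetime
\[ \DD:=\{\varrho<\tfrac\gamma8|\log\sigma|\},\qquad\DD':=\{\varrho<\tfrac\gamma{16}|\log\sigma|\}. \]
Since $\square R\geq0$ and $R>0$, the bound (\ref{eq_tail}) gives $R\geq\frac14$ on $\DD$. At points of $\DD$ where $R\leq\sigma^{-3}$, Step 1 and $E\leq1+\gamma/100$ give
\begin{equation}\label{eq_KG}
|K^i|\leq\sigma^{1+\gamma/2}R,\qquad|G^{ij}|\leq\sigma^{\gamma/2}(1+\sigma^2R).
\end{equation}
As $\sigma^2R\leq1+G^{11}$, such points satisfy $R\leq2\sigma^{-2}$. So $R$ takes no values in $(2\sigma^{-2},\sigma^{-3}]$ on $\DD$. By the minimum principle for $\varrho$, every component of $\DD$ meets the initial slice, where $R\leq2\sigma^{-2}$. Hence $R\leq2\sigma^{-2}$ and (\ref{eq_KG}) hold on all of $\DD$. This proves (a), because $(p,t)\in\DD'$.

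\emph{Step 3: The local geometry.}
We show that (b) holds at every point of $\DD'$. Take a sequence of counterexamples with $\sigma\to0$, and let $\lambda\geq\frac14$ be the scalar curvature at the bad point. Rescale the time-slice by $\lambda$ and the functions $x^i$ by $\sqrt\lambda$, and normalize $x^i$ to vanish at the bad point. Since $\varrho$ is $1$-Lipschitz, $\DD$ contains larger and larger balls around this point. We may assume that $\sigma\sqrt\lambda\to a\in[0,\sqrt2]$.

By (\ref{eq_Shi}) and noncollapsing, we can pass to a limit on a ball of definite size, and the jets at the basepoints converge. By (\ref{eq_KG}) the limit satisfies
\[ \nabla^2x^i=a\,\delta^{i1}\Ric,\qquad\langle\nabla x^i,\nabla x^j\rangle=\delta^{ij}-a^2\delta^{i1}\delta^{j1}R. \]

Suppose that $a>0$. Then Step 2 bounds the rescaled curvature on all the large balls, so the limit is complete. It splits as the product of $\IR^{n-3}$ with a non-flat, $\kappa$-noncollapsed, complete steady gradient soliton of dimension $3$. By Brendle's theorem \cite{Br1}, such a soliton is $\mathrm{Bry}$ up to scaling.

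Suppose that $a=0$. Then the limit is locally a product $\Sigma^2\times\IR^{n-2}$. Far enough along the sequence, $x=(x^1,\ldots,x^{n-2})$ is a submersion near the basepoint. There are no fixed points in this region, because at a fixed point the gradients of invariant functions span at most $n-3$ dimensions. So the orbits are open in the fibers of $x$, and $R$ is locally constant on these fibers. Thus $\Sigma$ has constant positive curvature.

In both cases the limiting jet lies in $\KK$. Moreover, in both cases every plane in $\ker dx$ at the basepoint has positive curvature in the limit. The orbit planes lie in $\ker dx$ and have curvature at most $1/2u$, so $Ru$ stays bounded. This is a contradiction.

\emph{Step 4: The vanishing time.}
We claim that $Q\leq C\sigma^2R$ on $\DD'$. If $\sigma^2R\geq\frac14$, this follows from $Q\leq3$. Otherwise (\ref{eq_KG}) shows that the $\nabla x^i$ form a uniformly non-degenerate basis of the horizontal space. Restricting $\nabla^2x^i$ to the orbit plane gives $|\nabla u|\leq C\sigma Ru$, so $Q\leq C\sigma^2R^2u\leq C\sigma^2R$ by Step 3.

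Write $\nu_{t'}=\nu_{p,t;t'}$. Since $\square R=2|{\Ric}|^2$ and $R>0$,
\[ \int_0^t\!\!\int R\,d\nu_{t'}dt'\leq C\Big(\int_0^t\!\!\int|{\Ric}|^2d\nu_{t'}dt'\Big)^{1/2}\leq C\sqrt{R(p,t)}\leq C\sigma^{-1}. \]
By (\ref{eq_tail}), the complement of $\DD'$ has $\nu_{t'}$-measure at most $e^{-c(\log\sigma)^2}$. Therefore $\int_0^t\int Q\,d\nu_{t'}dt'\leq C\sigma$, and (\ref{eq_w}) gives $|w(p,t)-\int w\,d\nu_0|\leq C\sigma$. Lastly, the bounds on $|\nabla u|$ and $u$ in Definition~\ref{Def_ramp}, together with (\ref{eq_tail}), give $|\int w\,d\nu_0-w(x_0,0)|\leq C\sigma$. This proves (c). \qed

\section{A degenerate neckpinch}\label{sec_Y}

\subsection{Setup and statement of the result}
We consider flows $ds^2+u\,g_S$ on $S^3$. Here $s$ is the signed distance from an orbit, which we move with velocity $-u_s/u$. Along worldlines we then have
\begin{equation}\label{eq_sdot}
\partial_ts=\frac{u_s}u+\frac12\int_0^s\frac{u_s^2}{u^2},
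\end{equation}
and in the coordinates $(s,t)$ equation (\ref{eq_w}) becomes
\begin{equation}\label{eq_1d}
w_t-w_{ss}=\mathcal F:=-\Big(\frac{w_s}u+\frac12\int_0^s\frac{w_s^2}{u^2}\Big)w_s.
\end{equation}
Let $H_j(s,t)$ be the polynomial solution of the heat equation with $H_j(s,0)=s^j$. Set $\rho:=|s|+\sqrt\tau$ and $\NN_a:=\{|s|\leq a\tau^\beta\}$. On $\NN_a$ we have $\rho^k\leq C\tau^5$.

\begin{Proposition}\label{Prop_Y}
If $\tau_0$ is small, then there is a $\frac\delta2$-controlled flow $(S^3,(g^Y_t)_{t\in[-\tau_0,0)})$ with $R\leq\frac12\tau^{-10}$ and
\begin{equation}\label{eq_N}
|w-H_k|\leq\rho^N\qquad\text{on }\NN_4.
\end{equation}
\end{Proposition}

\subsection{The initial metrics}
Let $U$ be a large constant. Where $\frac34\tau_0\leq\tau_0+H_k\leq U\tau_0$, we set at time $-\tau_0$
\[ u:=\tau_0+H_k+\chi_0(s/\tau_0^\beta)\sum_{j=0}^N\xi^0_jH_j,\qquad|\xi_j^0|\leq2\tau_0^{(N+1-j)/2}. \]
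Here $\chi_0=1$ on $[-5,5]$ and $\chi_0=0$ outside $[-6,6]$, and the numbers $\xi^0_j$ are parameters.

On the right we close up with a standard cap of positive scalar curvature at scale $\sqrt{U\tau_0}$. On the left we attach the Bryant soliton whose profile agrees with $\tau_0+H_k$ to first order at the point where this function equals $\frac23\tau_0$. We interpolate over an interval of length $c\tau_0^{1/k}$, so that the region $u\leq\frac12\tau_0$ on the left is exactly Bryant.

On the end of a Bryant soliton with $R+|\nabla f|^2=m^{-2}$ we have $u_s=m(1+o(1))$ and $|u_{ss}|\leq Cm^2/u$. So on the part of the neck where $|s|\geq\tau_0^\beta$ and $\frac18\tau_0\leq u\leq U\tau_0$,
\[ 4\tau_0^5\leq u_s\leq C\tau_0^{1-1/k},\qquad|u_{ss}|\leq C\tau_0^{-\beta}u_s. \]
These metrics satisfy (\ref{eq_init}) with $C_0$ independent of $U$ and $\tau_0$, once $\tau_0\leq\ov\tau_0(U)$. Every point with $|s|\geq\tau_0^\beta$ is of one of two types:
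\begin{enumerate}[label=(\Roman*)]
\item It lies in the right cap, or it has $u\geq\frac12U\tau_0$.
\item It is the center of a $\sigma$-ramp of slope at least $2\tau_0^5$, with $\sigma\leq\tau_0^{1/3}$ and $\frac14\tau_0\leq r^2\leq U\tau_0$. To see this, use (R1) with $r^2=u$ if $u\geq\frac14\tau_0$, and (R2) with $r^2=\tau_0$ otherwise.
\end{enumerate}
We fix $U$ so large that, by pseudolocality \cite[10.3]{Pe} and Shi's estimates, $|\nabla^j{\Rm}|\leq\frac\delta2\tau_0^{-1-j/2}$ for $j\leq2$ on the ball of radius $c\sqrt{U\tau_0}$ around any point of type (I). This bound holds up to time $\tau_0$, as long as the flow exists.

\subsection{Estimates on the neck}

\begin{Lemma}\label{Lem_der}
Suppose that the flow exists and satisfies (\ref{eq_N}) on $[-\tau_0,t_1]$, $t_1<0$. Then on this time-interval
\begin{alignat}{2}
|\partial_s^jw|&\leq C_j\tau^{5-j/2}&\qquad&\text{for }|s|\leq4(\tfrac32\tau)^\beta,\label{eq_crude}\\
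|\partial_s^j(w-H_k)|&\leq C\rho^N\tau^{-j/2}&&\text{on }\NN_3,\quad j\leq2,\label{eq_fine}\\
|\mathcal F|&\leq\rho^{N+1}&&\text{for }|s|\leq4(\tfrac32\tau)^\beta.\label{eq_F}
\end{alignat}
\end{Lemma}

\begin{proof}
We prove (\ref{eq_crude}) by induction over time. At time $-\min\{2\tau,\tau_0\}$, the region $|s|\leq4(2\tau)^\beta$ satisfies $|w|\leq C\tau^5$, and it is $o(1)$-close to a cylinder at scale $\sqrt\tau$ as $\tau_0\to0$. Shrink this region by $\tau^{1/4}$ at both ends. By pseudolocality and uniqueness of the shrinking cylinder, its worldlines remain $o(1)$-close to a cylinder until time $-\tau$.

There $\square w=-\langle\nabla w/u,\nabla w\rangle$ is a linear equation with drift at most $C\tau^{-1/2}$. After shrinking by $\tau^{1/4}$ once more, the maximum principle with an exponential barrier gives $|w|\leq C\tau^5$, because $\tau^{1/4}\gg\sqrt\tau|\log\tau|$. Interior estimates give the derivative bounds, with constants that do not grow during the induction. By (\ref{eq_sdot}), $|\partial_ts|\leq\tau^3$ along worldlines. The total loss in $s$ is therefore much less than $\tau^\beta$, which proves (\ref{eq_crude}).

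Now apply interior estimates at scale $\sqrt\tau$ to $w-H_k$, and use $\tau\geq c\rho^{k/5}$. Viewing $\mathcal F$ as a drift term, we first get $|w_s|\leq C\rho^{k-1}$ on $\NN_{7/2}$. This gives $|\mathcal F|\leq C\rho^{2k-2}/\tau\leq C\rho^{8k/5}$ there. A second application gives (\ref{eq_fine}). Outside $\NN_3$, the bound (\ref{eq_crude}) gives $|\mathcal F|\leq C\tau^8\leq C\rho^{8k/5}$. Since $8k/5>N+2$, we obtain (\ref{eq_F}).
\end{proof}

Let $\chi$ be a cutoff function with $\chi(y)=1$ for $|y|\leq4(\frac65)^\beta$ and $\chi(y)=0$ for $|y|\geq4(\frac32)^\beta$. Define
\begin{gather*}
v:=\chi(s/\tau^\beta)(w-H_k),\qquad\xi_j(t):=\frac1{j!}\partial_s^j\big(e^{\tau\partial_s^2}v(\cdot,t)\big)(0),\\
\|\xi\|^2:=\sum_{j=0}^N\xi_j^2\,\tau^{-(N+1-j)}.
\end{gather*}
The map $\xi^0\mapsto\xi(-\tau_0)$ is linear and close to the identity in this norm. So we may parametrize our initial metrics by the ball $\|\xi(-\tau_0)\|\leq1$.

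\begin{Lemma}\label{Lem_xi}
In the setting of Lemma~\ref{Lem_der}, suppose that $\|\xi\|\leq1$ on $[-\tau_0,t_1]$. Then $|w-H_k|\leq\frac12\rho^N$ on $\NN_4$. Moreover, $\frac d{dt}\|\xi\|^2>0$ whenever $\|\xi\|=1$.
\end{Lemma}

\begin{proof}
By Lemma~\ref{Lem_der} we have $v_t-v_{ss}=F_1+F_2$, where $|F_1|\leq\rho^{N+1}$ and $F_2$ is bounded and supported in $\{|s|\geq4(\frac65\tau)^\beta\}$. Let $\Gamma$ be the heat kernel on $\IR$. For $Z=(s,t)$, let $\Gamma_N(Z,Z')$ be the Taylor polynomial of $Z\mapsto\Gamma(Z-Z')$ at the origin, of parabolic degree $N$. Then $v-\sum\xi_j(t)H_j$ is given by Duhamel's formula over the times $t'\leq t$, with $\Gamma$ replaced by $\Gamma-\Gamma_N$.

Let $Z\in\NN_4$, and write $\rho,\rho'$ for the values of $\rho$ at $Z,Z'$. Where $\rho'\geq C\rho$ we have $|\Gamma-\Gamma_N|\leq C\rho^{N+1}\rho'^{-N-2}$, so this part of $F_1$ contributes at most $C\rho^{N+1}$. The remaining part of $F_1$ contributes at most $C\rho^{N+3}$, by estimating $\Gamma$ and $\Gamma_N$ separately.

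At time $-\tau'$, the support of $F_2$ has spatial distance at least $c\tau'^\beta\gg\sqrt{\tau'}$ from the segment between $0$ and $Z$. So the derivatives of $\Gamma$ along this segment are smaller than any power of $\tau'$, and $F_2$ contributes at most $C\rho^{N+1}$. The same holds for the initial condition, which differs from a polynomial solution of degree at most $N$ only outside the same distance. Since $|\sum\xi_jH_j|\leq C\rho^{N+1}$, we obtain $|v|\leq C\rho^{N+1}\leq\frac12\rho^N$.

The same bounds on $F_1,F_2$ give $|\xi_j'|\leq C\tau^{(N+1-j)/2}$. Hence $\frac d{dt}\|\xi\|^2\geq\tau^{-1}\|\xi\|^2-C\|\xi\|$, which proves the last claim.
\end{proof}

\subsection{Estimates away from the neck}
Suppose that (\ref{eq_N}) and $R\leq\tau^{-10}$ hold and that the flow is $\delta$-controlled. Then every point with $\tau^\beta\leq|s|\leq2\tau^\beta$ is the center of a ramp of slope at least $2\tau^5$. Indeed, take $r^2=u$ and $\sigma=u_s/r\in[\tau^5,\tau^4]$. By (\ref{eq_fine}), the error in (R1) is $O(\tau^{1/3}\sigma(1+|z|^2))$, and $\tau^{1/3}\ll\sigma^{4\gamma}$.

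\begin{Lemma}\label{Lem_cover}
Let $(p,t)$ be a point, let $\tau_*\in[|t|,\tau_0]$, and suppose that the above assumptions hold on $[-\tau_0,-\tau_*]$. Then one of the following is true:
\begin{enumerate}
\item $|\nabla^j{\Rm}|(p,t)\leq\frac\delta2\tau_0^{-1-j/2}$ for $j\leq2$.
\item For some $\tau'\in[\tau_*,\tau_0]$, an $H_n$-center of $(p,t)$ at time $-\tau'$ is the center of a $\sigma$-ramp of slope at least $2\tau'^5$, with $\sigma\leq\tau_0^{1/3}$ and $\frac14\tau'\leq r^2\leq U\tau_0$.
\item An $H_n$-center of $(p,t)$ at time $-\tau_*$ lies in $\NN_2$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Choose a finite decreasing sequence of numbers $\tau'$ from $\tau_0$ to $\tau_*$ with consecutive ratios at most $2$, and choose $H_n$-centers at the times $-\tau'$. We will use that $\frac d{dt'}\int\phi\,d\nu_{p,t;t'}=\int\square\phi\,d\nu_{p,t;t'}$.

Suppose that the first center is of type (I). Let $\phi$ be a cutoff function on the corresponding ball with $|\square\phi|\leq C/U\tau_0$. If $U$ was chosen large enough, then $\phi(p)>0$, which gives (1). If the first center is of type (II), then we have (2).

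Suppose now that a center $z$ at time $-\tau'$ lies in $\NN_1$. Let $\phi$ be a function of $s$ that cuts off at distance $D\sqrt{\tau'}$ from $z$, so that $|\square\phi|\leq C/D\tau'$. For a large constant $D$ we still have $\int\phi\,d\nu\geq\frac34$ at the next time. So the $s$-coordinate of the next center differs from that of $z$ by at most $C\sqrt{\tau'}$, and the next center lies in $\NN_2$. If it is not in $\NN_1$, then we have (2). Otherwise we continue, and if the process reaches $\tau_*$, then we have (3).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop_Y}]
Fix a parameter. Consider the maximal time-interval on which the flow exists, is $\delta$-controlled, and satisfies $R\leq\tau^{-10}$, (\ref{eq_N}) and $\|\xi\|\leq1$. Apply Lemma~\ref{Lem_cover} with $\tau_*=-t$. In case (2) we use Proposition~\ref{Prop_ramp}, and in case (3) the point $p$ itself lies in $\NN_2$, so we use (\ref{eq_crude}). It follows that the flow is $\frac\delta2$-controlled and that $R\leq\frac12\tau^{-10}$. Lemma~\ref{Lem_xi} improves (\ref{eq_N}).

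So the interval can end before time $0$ only because $\|\xi\|$ crosses $1$, and it does so transversally. If this happened for every parameter, then the normalized value of $\xi$ at the exit time would define a continuous retraction of the parameter ball onto its boundary. This is impossible, so for some parameter the interval is $[-\tau_0,0)$.
\end{proof}

\subsection{Two linearized solutions}
Write an invariant symmetric $2$-tensor on the neck as $h=(f/\tau)\,u\,g_S+e\,ds^2$.

\begin{Lemma}\label{Lem_lin}
If $\tau_0$ is small, then there are invariant solutions $h_0,h_1$ of the Lichnerowicz heat equation on $g^Y_t$ whose components $f_j,e_j$ satisfy on $\NN_3$
\[ f_j=s^j+O(\rho^2),\quad\partial_sf_j=j+O(\rho),\quad|\partial_s^2f_j|\leq C,\quad|\partial_s^le_j|\leq C\tau^{-l/2}\ \ (l\leq2). \]
\end{Lemma}

\begin{proof}
By (\ref{eq_crude}) we can take $h_0=2\Ric$. Let $h$ be the solution with initial condition $f=s\chi_0(s/\tau_0^\beta)$, $e=0$. By Lemma~\ref{Lem_AC}(a), the ratio $|h|/R$ satisfies the maximum principle. So $|f|+\tau|e|\leq C$ on the region in (\ref{eq_crude}).

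With $\varphi=f/\tau$ and $\mu=u_s/2u$, the equation for $h$ reads
\[ \square\varphi=2K_1\varphi+2K_0e-2\mu^2(\varphi-e),\qquad\square e=4K_0\varphi+4\mu^2(\varphi-e). \]
By (\ref{eq_crude}), the coefficients $K_0$, $\mu^2$ and $2K_1-1/\tau$ are $O(\tau^3)$. Together with interior estimates, this gives
\[ f_t-f_{ss}=O(\tau^3),\qquad e_t-e_{ss}=O(\tau^2), \]
and each $s$-derivative of the right-hand sides costs a factor $\tau^{-1/2}$.

Multiply by $\chi(s/\tau^\beta)$ and apply Duhamel's formula. The cutoff terms are negligible on $\NN_4$, as in Lemma~\ref{Lem_xi}. We obtain that $e$ is bounded and that $f-s$, its first two $s$-derivatives and its $t$-derivative are $o(1)$ as $\tau_0\to0$, uniformly up to $t=0$. So $f=c_0+c_1s+O(\rho^2)$ and $f_s=c_1+O(\rho)$ with $c_1\geq\frac12$. Set $h_1:=(h-c_0h_0)/c_1$.
\end{proof}

\section{Perturbations of the product flow}\label{sec_pert}

\subsection{Statement of the result}
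Fix $\tau_0$ and $g^Y_t$. Let $T$ be a product of $n-3\geq1$ circles of length at least $10$, and let $\ov g_t:=g^Y_t+d\theta^2$ on $M=S^3\times T$. Let $a_0,a_1$ be trigonometric polynomials on $T$ with $|a_1|\leq k+1$, and assume that
\[ P(y,\theta):=y^k+a_1(\theta)y+a_0(\theta) \]
has no critical points on $\IR\times T$. Let $a_j(\theta,t)$ be the solution of the heat equation on $T\times\IR$ that equals $a_j$ at $t=0$. Then
\[ h^{\mathrm{lin}}:=\eta^{k-1}a_1(\theta,t)h_1+\eta^ka_0(\theta,t)h_0 \]
solves the Lichnerowicz heat equation on $\ov g_t$. Let $g_t$ be the Ricci flow with initial condition $\ov g+h^{\mathrm{lin}}$ at time $-\tau_0$, and set $\tau_1:=\eta^6$. From now on constants may depend on all these data except $\eta$.

\begin{Proposition}\label{Prop_pert}
If $\eta$ is small, then $g_t$ exists and is $\delta$-controlled on $[-\tau_0,\tau_0]$, and $R\leq|t|^{-10}$ for $|t|\geq\tau_1$. Moreover, there are maps
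\[ (\mathsf s,\Theta):M\times[-\tau_1,0]\longrightarrow\IR\times T \]
such that $\Theta$ is $4$-Lipschitz on each time-slice and such that, wherever $|\mathsf s|\leq3\eta$,
\begin{equation}\label{eq_shape}
\big|u+t-\eta^kP(\mathsf s/\eta,\Theta)\big|\leq C\eta^{k+1},\qquad Ru\leq C.
\end{equation}
\end{Proposition}

\subsection{Proof}
\emph{Step 1: The flow until time $-\tau_1$.}
Let $\ov g+h$ be the Ricci--DeTurck flow with background $\ov g_t$ and the same initial condition. Then $h$ solves the Lichnerowicz heat equation with a source bounded by
\[ C\big(|h||\nabla^2h|+|\nabla h|^2+|{\Rm}||h|^2\big). \]
On $\ov g_t$ we have $c\leq R\leq\tau^{-10}$. So by Lemma~\ref{Lem_AC}(a), the linear solution operator from any earlier time to time $-\tau$ has norm at most $C\tau^{-10}$ on $C^0$. As long as $h$ is small, interior estimates at scale $\tau^5$ bound each derivative at the cost of a factor $C\tau^{-5}$.

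So as long as $|h|\leq C\eta^{k-1}\tau^{-10}$, the source is at most $C\eta^{2k-2}\tau^{-30}$, and Duhamel's formula gives $|h-h^{\mathrm{lin}}|\leq C\eta^{2k-2}\tau^{-40}$. For $\tau\geq\tau_1$ this closes the continuity argument. Including derivatives, we obtain on $[-\tau_0,-\tau_1]$
\begin{equation}\label{eq_h}
\begin{aligned}
\|h\|_{C^4}&\leq C\eta^{k-1}\tau^{-30}\leq\eta^{200}\tau^{100},\\
\|h-h^{\mathrm{lin}}\|_{C^4}&\leq C\eta^{2k-2}\tau^{-60}\leq\eta^{k+1}.
\end{aligned}
\end{equation}
On this time-interval we identify $g_t$ with $\ov g+h$. By the first bound, $g_t$ is $\delta$-controlled and satisfies $R\leq\tau^{-10}$. All ramps used in Lemma~\ref{Lem_cover} remain ramps for $g_t$, with the same $\sigma$ and $r$. So that lemma holds for $g_t$, with the same proof, whenever $\tau_*\geq\tau_1$.

\emph{Step 2: Ramps at time $-\tau_1$.}
We claim that every point of $\NN_2$ at time $-\tau_1$ is the center of a ramp with $r^2=u\approx\tau_1$ and slope at least $c\eta^k$. Set $\lambda:=|s|+\eta$ and
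\[ W:=H_k+\eta^{k-1}a_1f_1+\eta^ka_0f_0\qquad\text{at time }-\tau_1. \]
By Lemma~\ref{Lem_lin} and since $\sqrt{\tau_1}=\eta^3$, we have $W=\eta^kP(s/\eta,\theta)+W'$ on $\NN_3$, where
\begin{gather*}
|W'|\leq C\lambda^{k+1},\qquad|\partial_sW'|\leq C\lambda^k,\\
|\partial_\theta W'|\leq C\eta^{k-1}\lambda^2,\qquad|\nabla^2W|\leq C\lambda^{k-2}.
\end{gather*}
For $|s|\leq2\eta$ we have $(\eta\partial_s,\partial_\theta)W=\eta^k(dP+O(\eta))$, and $dP\neq0$. For $|s|\geq2\eta$ we have $\partial_sW\geq c\lambda^{k-1}$. So in both cases
\[ c\lambda^k\leq|\nabla W|\leq C\lambda^{k-1}. \]

Fix a point in $\NN_2$ and set $\sigma:=|\nabla W|/r$ there, so that $\eta^k\leq\sigma\leq\tau_1^4$. Choose rescaled Euclidean coordinates $z$ on the base with $\partial_{z_1}$ in the direction of $\nabla W$. The rescaled metric differs from $(1+\sigma z_1)g_S+dz^2$ by four kinds of terms:
\begin{itemize}
\item the second order part of $W$;
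\item the terms of $h^{\mathrm{lin}}$ that contain $e_j$ or $w/\tau$, which are $O(\eta^{k-1})$;
\item the error (\ref{eq_fine}), which is $O(\lambda^N/\tau_1)$;
\item the error $h-h^{\mathrm{lin}}$, which is $O(\eta^{k+1})$.
\end{itemize}
In $C^2$ their sum is $O(\lambda^{k-2}(1+|z|^2))$. Since $\sigma\geq c\lambda^k\eta^{-3}$ and $\lambda\geq\eta$, we have $\lambda^{k-2}\leq C\eta\sigma\leq\sigma^{1+4\gamma}$. So (R1) holds, and the claim follows. The same estimates show that at time $-\tau_1$
\begin{equation}\label{eq_wP}
w=\eta^kP(s/\eta,\theta)+O(\eta^{k+1})\qquad\text{for }|s|\leq4\eta.
\end{equation}

\emph{Step 3: The flow after time $-\tau_1$.}
Suppose that the flow exists and is $\delta$-controlled up to a time $t\in[-\tau_1,\tau_0]$. Apply Lemma~\ref{Lem_cover} to a point $(p,t)$, with $\tau_*=\max\{\tau_1,t\}$.

If $t\leq\tau_1$, then in case (3) the $H_n$-center is the center of a ramp by Step 2. If $t>\tau_1$, then case (3) cannot occur. Indeed, at time $-t$ we have $|w|\leq Ct^5$ on $\NN_3$, so (\ref{eq_w}) and (\ref{eq_tail}) would give
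\[ t\leq w(p,t)\leq\int w\,d\nu_{p,t;-t}\leq t^4. \]
The last inequality holds once $t$ is small; for $\tau_0$ chosen small enough and $\eta$ small it holds for all $t\leq\tau_0$.

So by Proposition~\ref{Prop_ramp}, every point at time $t$ is $\frac\delta2$-controlled and satisfies $R\leq C\eta^{-2k}$. If $t\geq\tau_1$, then we also get $R\leq t^{-10}$. By continuity, the flow exists and is $\delta$-controlled up to time $\tau_0$.

\emph{Step 4: The shape of the time-slices.}
Embed $T$ isometrically in $\IR^{2n-6}$ as a product of round circles. Let $X=(\mathsf s,X')$ be the vector-valued solution of the heat equation on $[-\tau_1,0]$ with initial condition $(s,\theta)$. It is $2$-Lipschitz on every time-slice. If $z$ is an $H_n$-center of $(p,t)$ at time $-\tau_1$, then
\[ |X(p,t)-X(z,-\tau_1)|\leq C\eta^3. \]
So $X'$ stays close to $T$, and its nearest point projection $\Theta$ onto $T$ is $4$-Lipschitz.

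If $|\mathsf s(p,t)|\leq3\eta$, then by Step 2 the point $z$ is the center of a ramp with $r\approx\eta^3$ and slope at most $C\eta^{k-1}$. Proposition~\ref{Prop_ramp} gives $Ru\leq C$ and $|w(p,t)-w(z,-\tau_1)|\leq C\eta^{k+2}$. Together with (\ref{eq_wP}), this proves (\ref{eq_shape}). \qed

\section{Proofs of the main theorems}\label{sec_proofs}

\subsection{A long finger}
Let $L<\infty$. Suppose that the box $\mathcal B=[-2,3]\times[-1,1]^{n-4}$, with coordinates $(\zeta,\zeta')$, is embedded in $T$ in such a way that every path in $\mathcal B$ from $\{\zeta=0\}$ to $\{\zeta=1\}$ has length at least $4L$.

If $n\geq5$, then this can be arranged for a \emph{fixed} torus and every $L$, by taking a thin neighborhood of a long segment of an irrational line. If $n=4$, then we take a long circle. Let $\theta_0$ be the point $(\zeta,\zeta')=(0,0)$.

\begin{Lemma}\label{Lem_finger}
There are $a_0,a_1$ as in Section~\ref{sec_pert} such that:
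\begin{enumerate}[label=(\alph*)]
\item $P(-1,\theta_0)>1$ and $P(2,\theta_0)>1$.
\item Let $\mathcal W:=\{-3<y<0\}\times(\mathcal B\cap\{\zeta<1\})$. Then $P<-\frac12$ on $\partial\mathcal W\setminus\{\zeta=1\}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Choose cutoff functions $\chi_1(\zeta)$ and $\chi_2(\zeta')$ whose product is supported in the interior of $\mathcal B$, with $\chi_1=1$ on $[-1,2]$ and $\chi_2(0)=1$. Set $a_1:=1-(k+1)\chi_1\chi_2$. Let $a_0$ be a smooth function on $T$ that equals $A(\zeta)$ on $\mathcal B$, where
\[ A'>(k+1)|\chi_1'|,\qquad A(0)=-2,\qquad A(1)=-1. \]
Since $k$ is odd, $\partial_yP=0$ implies $\theta\in\mathcal B$ and $|y|\leq1$. At such points $\partial_\zeta P=y\,\partial_\zeta a_1+A'>0$. So $P$ has no critical points.

We have $P(-1,\theta_0)=k-3$ and $P(2,\theta_0)=2^k-2k-2$, which gives (a). On $\ov{\mathcal W}$ we have $a_0\leq-1$. Moreover $y^k+a_1y\leq0$ if $y=0$, if $y=-3$, or if $y\leq0$ and $\theta\in\partial\mathcal B$. This gives (b). Lastly, all these properties persist if we replace $a_0,a_1$ by $C^1$-close trigonometric polynomials.
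\end{proof}

\subsection{The two points}
Apply Proposition~\ref{Prop_pert} to these functions. Let $p,q\in M$ be points that at time $-\tau_1$ have the same $S^2$-coordinate and satisfy $(s,\theta)=(-\eta,\theta_0)$ and $(2\eta,\theta_0)$, respectively.

\begin{Lemma}\label{Lem_pq}
If $\eta$ is small, then $d_{-\tau_0}(p,q)\leq C\eta$ and $d_0(p,q)\geq L/2$.
\end{Lemma}

\begin{proof}
Along the worldlines of $\ov g_t$ in the neck, the velocity (\ref{eq_sdot}) is at most $\tau^3$, and it is uniformly Lipschitz in $s$. By (\ref{eq_h}), the worldlines of $g_t$ move relative to these with a horizontal velocity of at most $C\eta^{200}$. So $p$ and $q$ remain in $\NN_1$ when we go backward in time, and Gronwall's inequality gives the first bound.

Next consider the map $X$ from Step 4 along the worldline of $p$ or $q$, for $t\geq-\tau_1$. As long as $X$ has moved by less than $\eta^2$, Lemma~\ref{Lem_finger}(a) and (\ref{eq_shape}) give $u\geq|t|$, and hence $R\leq C/|t|$. By (\ref{eq_Shi}) and interior estimates for the Lipschitz solution $X$,
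\[ |\partial_tX|=|\triangle X|\leq C\big(|t|^{-1/2}+(t+\tau_1)^{-1/2}\big). \]
The integral of the right-hand side is at most $C\eta^3$. So at time $0$, the values of $(\mathsf s/\eta,\Theta)$ at $p$ and $q$ are within $C\eta^2$ of $(-1,\theta_0)$ and $(2,\theta_0)$. In particular, the first lies in $\mathcal W$ and the second does not.

Take any path from $p$ to $q$ at time $0$. Its image under $(\mathsf s/\eta,\Theta)$ must leave $\mathcal W$. Since $u\geq0$, the estimate (\ref{eq_shape}) shows that $P\geq-C\eta$ along the image until it does so. By Lemma~\ref{Lem_finger}(b), it leaves through $\{\zeta=1\}$. So the image of the path under $\Theta$ has length at least $4L-C\eta^2$. Since $\Theta$ is $4$-Lipschitz, the path has length at least $L/2$.
\end{proof}

\subsection{Conclusion}
We rescale parabolically and shift time so that $[-\tau_0,\tau_0]$ becomes $[0,2]$. This multiplies all distances by the fixed factor $\tau_0^{-1/2}>1$.

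\begin{proof}[Proof of Theorem~\ref{Thm_diam}]
Fix the torus $T$, which has dimension at least $2$. For each $i$, apply Lemma~\ref{Lem_finger} with $L=2i$. Then choose $\eta_i\leq1/i$ so small that Proposition~\ref{Prop_pert} and Lemma~\ref{Lem_pq} apply and that $\|h^{\mathrm{lin}}\|_{C^i}\leq1/i$ at the initial time. The initial metrics converge smoothly to $\ov g_{-\tau_0}$, which gives (a). Assertion (b) follows from (\ref{eq_Shi}) and the bound $R\leq|t|^{-10}$ for $|t|\geq\eta_i^6$. Assertion (c) follows from Lemma~\ref{Lem_pq}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm_dist}]
Choose $T$ and $a_0,a_1$ as above, with $2L$ in place of $L$, and let $\eta\to0$. The initial metrics converge to $g^Y_{-\tau_0}+d\theta^2$, whose curvature and injectivity radius are bounded independently of $L$. The assertions about distances follow from Lemma~\ref{Lem_pq}.
\end{proof}

\end{document}
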